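\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\paragraph{\it #1.}}{\hfill$\square$\vskip0.4cm}
\newenvironment{remark}{\paragraph{\it Remark.}}{\vskip0.4cm}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\V{\mathcal{V}}
\def\T{\mathcal{T}}
\def\NS{\mathrm{NS}}

\begin{document}

\title{Log-concavity of the $g$-vector of a Matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Swartz and Hausel showed that the $g$-vector of a coloop-free matroid complex obeys McMullen's $g$-inequalities. We prove that it is also log-concave, in a sharp form for which uniform matroids give equality. More generally, the differences $h_j-h_i$, whose non-negativity is the numerical content of the injective Hard Lefschetz theorem, are log-concave along the rows, the columns and both diagonals of the Lefschetz range. This contains the known log-concavity of the $h$-vector and shows that the complementary vector $h_{k-i}-h_i$ is log-concave. No representability is assumed. All the inequalities come from one Hodge index theorem, which couples a matroid with a rank two vector bundle on a projective variety. Unlike the $g$-inequalities, they can fail for pure $O$-sequences, even for log-concave ones.
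\end{abstract}

\section{Introduction}

Let $\M$ be a coloop-free matroid complex of rank $k\geq 1$ with $h$-vector $(h_0,\dots,h_k)$. Put $h_i=0$ for all other $i$, and $g_i=h_i-h_{i-1}$. Chari \cite{chari} proved in 1997 that
\begin{equation}\label{less}
h_i\leq h_j\qquad\mbox{for } i\leq j\leq k-i .
\end{equation}
Swartz \cite{swartz} and Hausel \cite{hausel} then showed that the $g$-vector $(g_0,\dots,g_{\lfloor k/2\rfloor})$ satisfies the {\em $g$-inequalities}: it is an $O$-sequence, that is, the Hilbert function of a graded algebra generated in degree one. For a rationally representable matroid the $h_i$ are the even Betti numbers of a toric hyperk\"ahler variety $Y$. Both results then reflect the injectivity of the Lefschetz maps $L^{j-i}:H^{2i}(Y)\to H^{2j}(Y)$ in the range (\ref{less}); see \cite{hausel-sturmfels,hausel}.

Later work went in two directions. In the first, the $g$-inequalities were extended to complexes with a convex ear decomposition \cite{swartz2} and to complexes which are doubly Cohen-Macaulay in characteristic two \cite{app}. For these complexes the {\em complementary vector} $(h_{k-i}-h_i)_{0\leq i<k/2}$ was shown to be a sum of $O$-sequences \cite{swartz2,larson-stapledon}. In that generality neither vector, taken on its own, satisfies any further restriction \cite{billera-lee,larson-stapledon}.

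The second direction is special to matroids. Dawson's conjecture $h_i^2\geq h_{i-1}h_{i+1}$ was proved by Huh \cite{huh} for matroids representable in characteristic zero. It was proved for all matroids by Ardila, Denham and Huh \cite{adh} and, with a correction term, by Berget, Spink and Tseng \cite{bst}.

Log-concavity passes from a sequence to its partial sums, but in general not to its differences. Our main result, Theorem~\ref{main}, is that for matroids it holds for the differences as well:
$$g_i^2\geq g_{i-1}g_{i+1}\qquad\mbox{for } 1\leq i\leq \frac{k+1}{2}.$$
When $g_1\geq 2$ we also prove, in the same range,
$$g_i^2-g_{i-1}g_{i+1}\geq \frac{(g_{i+1}-g_i)(g_i-g_{i-1})}{g_1-1},$$
which is an equality for uniform matroids of rank at least two. These bounds can lie far below the $g$-inequalities. For instance, if $g_1=100$ and $g_2=105$, the $g$-inequalities give $g_3\leq 560$, while we get $g_3\leq 110$. Every matroid $h$-vector is the beginning of the $g$-vector of another matroid, so Dawson's conjecture is a special case.

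The number $g_i$ is the dimension of the cokernel of a single Lefschetz map. Theorem~\ref{triangle} treats the cokernels of all its powers: in the range (\ref{less}), the array $h_j-h_i$ is log-concave along rows, columns, diagonals and antidiagonals. One of the antidiagonals is the complementary vector.

The plan is the following. In Section~\ref{matroids} we express the homogeneous $h$-polynomial $H(x,y)$ through a functional attached to the dual matroid. In Section~\ref{bundles} we let $x$ and $y$ be the Chern roots of a globally generated rank two bundle, and exhibit varieties on which integration takes differences of coefficients. Section~\ref{hodge} proves a Hodge index theorem in this setting by deletion and contraction. Sections~\ref{g} and~\ref{cokernels} deduce the inequalities, and Section~\ref{pure} compares them with Stanley's conjecture on pure $O$-sequences.

\section{Matroid complexes and their duals}
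\label{matroids}

Throughout, $\M$ is a coloop-free matroid complex of rank $k\geq1$ on a set of $n$ vertices. Its faces are the independent sets. Every vertex is a face, so $h_1=n-k$. The $h$-vector is given by
$$H(x,y):=\sum_{i=0}^k h_i\,x^{k-i}y^i=\sum_{I\in\M}y^{|I|}(x-y)^{k-|I|}.$$
The dual matroid $\M^*$ has rank $n-k$ and no loops. Its spanning sets are the complements of the faces of $\M$.

For the induction we need an arbitrary matroid $\N$ of rank $r$ on a finite set $E$, possibly with loops. Let $R$ be a commutative $\R$-algebra with two chosen elements $x,y$, and write
$$\tau=x-y,\qquad [m]=x^{m-1}+x^{m-2}y+\dots+y^{m-1}.$$

\begin{definition}
The $R$-linear map $\Phi_\N:R[\zeta_e:e\in E]\to R$ sends the monomial $\prod_e\zeta_e^{a_e}$ to $\tau^{\sum a_e-r}$ if $\{e:a_e>0\}$ spans $\N$, and to $0$ otherwise. For $S\subset E$ we put $\Pi_S=\prod_{e\in S}(y+\zeta_e)$.
\end{definition}

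Expanding the product gives, for $\N=\M^*$,
\begin{equation}\label{hphi}
\Phi_{\M^*}(\Pi_E)=H(x,y).
\end{equation}
Fix an element $e$ which is not a loop, and let $\overline F$ denote the result of substituting $\zeta_e=\tau$ in a polynomial $F$. The following rules are immediate on monomials:
\begin{align}
\Phi_\N(\zeta_e^2F)&=\tau\,\Phi_\N(\zeta_eF),\label{square}\\
\Phi_\N(\zeta_fF)&=\Phi_\N(\zeta_eF)\quad\mbox{if $f$ is parallel to $e$},\label{parallel}\\
\Phi_\N(\zeta_eF)&=\Phi_{\N/e}(\overline F).\label{contract}
\end{align}

\begin{lemma}\label{recursion}
Let $S\subset E$ contain no loops, and let $e\in S$. Let $P$ consist of $e$ and the elements of $S$ parallel to it, and put $m=|P|$ and $S'=S\setminus P$. Then $S'$ contains no loops of $\N/e$, and for every $F$
$$\Phi_\N(\Pi_SF)=y^m\,\Phi_\N(\Pi_{S'}F)+[m]\,\Phi_{\N/e}(\Pi_{S'}\overline F).$$
\end{lemma}

\begin{proof}
The loops of $\N/e$ are the loops of $\N$ and the elements parallel to $e$. By (\ref{parallel}) we may replace $\Pi_P$ by $(y+\zeta_e)^m$. This equals $y^m+\zeta_e\,p(\zeta_e)$ for a polynomial $p$ with $p(\tau)=[m]$. Now apply (\ref{contract}).
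\end{proof}

The next lemma is the numerical form of Chari's decomposition \cite{chari}.

\begin{lemma}\label{blocks}
If $S$ spans $\N$ and contains no loops, then $\Phi_\N(\Pi_S)$ is a non-empty sum of products $y^a[m_1]\cdots[m_r]$ of degree $|S|-r$, with $a\geq 0$ and all $m_j\geq1$.
\end{lemma}

\begin{proof}
If $S$ is empty then $r=0$ and $\Phi_\N(1)=1$. Otherwise use Lemma~\ref{recursion} with $F=1$ and induct on $|S|$. The set $S'$ spans $\N/e$, so the second term is a non-empty sum of the required kind. The first term is such a sum if $S'$ spans $\N$, and is zero if it does not.
\end{proof}

\section{Rank two bundles and Schubert varieties}
\label{bundles}

By a variety we mean a smooth connected complex projective variety. We write $\NS(X)\subset H^2(X,\R)$ for the real span of the divisor classes, and we omit pull-backs from the notation. Nef classes are limits of rational ample classes, and a product of $\dim X$ nef classes has non-negative integral \cite[Section 1.4]{lazarsfeld}.

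Say that a real quadratic form $Q$ has the {\em Hodge property} if it has at most one positive eigenvalue, that is, if it is not positive definite on any plane. This property is preserved by limits and by linear pull-backs. Writing $Q(D,D')$ for the associated bilinear form, it implies
\begin{equation}\label{reverse}
Q(D,D')^2\geq Q(D)\,Q(D')\qquad\mbox{whenever } Q(D')\geq 0 .
\end{equation}

We use the classical Hodge index theorem in the following form.

\begin{theorem}[Hodge]\label{classical}
If $\Omega$ is a product of $\dim X-2$ nef classes on a variety $X$, then $D\mapsto\int_X\Omega D^2$ has the Hodge property on $\NS(X)$.
\end{theorem}

For surfaces this is \cite[Theorem V.1.9]{hartshorne}. The general case follows by approximating the nef classes by rational ample ones and cutting down to a surface with Bertini's theorem; compare \cite[Section 1.6]{lazarsfeld}.

\begin{definition}
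A pair $(x,y)$ of classes in $\NS(X)$ is {\em admissible} if there are a globally generated rank two bundle $\V$ on $X$, a quotient line bundle $\mathcal L$ of $\V$, and a nef class $\delta$, such that
$$y=c_1(\mathcal L)+\delta,\qquad x=c_1(\V)-c_1(\mathcal L)+\delta .$$
\end{definition}

Thus $y$ is nef, while $x$ need not be. Let $\pi:X'=\PP(\V)\to X$ be the bundle of one-dimensional quotients, and put $\lambda=c_1(\mathcal O(1))+\delta$. Then $\lambda$ is nef, and $(x,y)$ remains admissible on $X'$. We have $\pi_*1=0$, $\pi_*\lambda=1$ and the projective bundle relation $(\lambda-x)(\lambda-y)=0$. Hence, for every polynomial $F$ with coefficients in the even cohomology of $X$,
\begin{equation}\label{push}
\pi_*F(\lambda)=\frac{F(x)-F(y)}{x-y},
\end{equation}
where the division is carried out formally. In particular $\pi_*\lambda^m=[m]$. Passing to $\PP(\V)$ once for each factor, we obtain
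\begin{equation}\label{positive}
\int_X\Omega\,[m_1]\cdots[m_s]\geq0
\end{equation}
whenever $\Omega$ is a product of nef classes of the complementary degree.

We will apply this to the following varieties. Here $[q^t]$ denotes the coefficient of $q^t$.

\begin{lemma}\label{schubert}
Let $d\geq1$ and $0\leq 2t\leq d+1$. There is a $d$-dimensional variety $X_{d,t}$ with an admissible pair $(x,y)$ such that, for every homogeneous polynomial $F$ of degree $d$,
$$\int_{X_{d,t}}F(x,y)=[q^t]\,(1-q)F(1,q).$$
\end{lemma}

\begin{proof}
Let $W=\C^{d-t+2}$. By assumption $\dim W\geq 2$, and $W$ contains a subspace $W_0$ of dimension $t+1$. Let $X_{d,t}$ be the Schubert variety of flags $F_1\subset F_2\subset W$ with $\dim F_j=j$ and $F_1\subset W_0$. It is the bundle $\rho:X_{d,t}\to\PP^t$ of lines in $W/F_1$, so it is smooth of dimension $t+(d-t)$.

Take $\V=F_2^*$, $\mathcal L=F_1^*$ and $\delta=0$. Then $y$ is the hyperplane class of $\PP^t$ and $x=-c_1(F_2/F_1)$. By the definition of Segre classes \cite[Sections 3.1, 3.2]{fulton},
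$$\sum_{j\geq0}\rho_*x^{d-t+j}=c(W/F_1)^{-1}=c(F_1)=1-y,$$
and lower powers of $x$ push forward to zero. So the integral of $x^{d-j}y^j$ is $1$ for $j=t$, is $-1$ for $j=t-1$, and vanishes otherwise.
\end{proof}

\section{A Hodge index theorem for matroids}
\label{hodge}

From now on $R$ is the even cohomology ring of a variety.

\begin{theorem}\label{index}
Let $\N$ be a matroid of rank $r$ on $E$, and let $S\subset E$ contain no loops. Let $(x,y)$ be an admissible pair on a variety $X$, and let $\Omega=\omega_1\cdots\omega_p$ be a product of $p\geq0$ nef classes, where $\dim X=p+|S|-r+2$. Then the quadratic form
$$Q(D)=\int_X\Omega\,\Phi_\N(\Pi_SD^2)$$
on $\NS(X)\oplus\bigoplus_{e\in E}\R\zeta_e$ has the Hodge property.
\end{theorem}

By (\ref{hphi}), the case $\N=\M^*$, $S=E$ gives the following statement, in which the $\zeta_e$ do not appear.

\begin{corollary}\label{hclass}
Let $(x,y)$ be admissible on $X$, and let $\Omega$ be a product of $\dim X-k-2$ nef classes. Then $D\mapsto\int_X\Omega\,H(x,y)D^2$ has the Hodge property on $\NS(X)$.
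\end{corollary}

\begin{proof}[Proof of Theorem~\ref{index}]
We induct on $|S|$, for all choices of the other data at once. Put $\nu=r-\mathrm{rk}(S)$ and write $D=D_0+\sum a_e\zeta_e$ with $D_0\in\NS(X)$.

\medskip\noindent{\it Case 1: $\nu\geq2$.}
If $\nu>2$ then $Q=0$. Let $\nu=2$. For $A\subset S$ and $|B|\leq 2$, the set $A\cup B$ spans $\N$ exactly when $A$ spans $\N|S$ and $B$ is a basis of $\N/S$. Therefore
$$Q(D)=2\gamma\sum_{\{e,f\}\ \mathrm{basis\ of}\ \N/S}a_ea_f,\qquad\mbox{where } \gamma=\int_X\Omega\,\Phi_{\N|S}(\Pi_S).$$
We have $\gamma\geq0$ by Lemma~\ref{blocks} and (\ref{positive}). Let $b_1,b_2,\dots$ be the sums of the $a_e$ over the parallel classes of the rank two matroid $\N/S$. Then $Q(D)=\gamma\big((\sum b_j)^2-\sum b_j^2\big)$, which has the Hodge property.

\medskip\noindent{\it Case 2: $\nu\leq1$ and $S$ is empty.}
Here $r=\nu$. If $r=0$ then $Q(D)=\int_X\Omega\,(D_0+\tau\sum a_e)^2$, and Theorem~\ref{classical} applies.

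If $r=1$, consider the hyperplane on which the coefficients $a_e$ of the non-loops sum to zero. All non-loops are parallel, so on this hyperplane (\ref{parallel}) lets us delete their terms from $D$. No monomial of what remains has spanning support. Thus $Q$ vanishes on a hyperplane, and so it has the Hodge property.

\medskip\noindent{\it Case 3: $\nu\leq1$ and $S$ is not empty.}
Choose $e\in S$, and let $m$ and $S'$ be as in Lemma~\ref{recursion}. With $X'$ and $\lambda$ as in Section~\ref{bundles}, define
\begin{align*}
Q_1(D_1)&=\int_X\Omega\,y^m\,\Phi_\N(\Pi_{S'}D_1^2), & D_1&\in\NS(X)\oplus\textstyle\bigoplus_{f\in E}\R\zeta_f,\\
Q_2(D_2)&=\int_{X'}\Omega\,\lambda^m\,\Phi_{\N/e}(\Pi_{S'}D_2^2), & D_2&\in\NS(X')\oplus\textstyle\bigoplus_{f\neq e}\R\zeta_f .
\end{align*}
The classes $y$ and $\lambda$ are nef, and the dimension condition holds in both cases. By induction $Q_1$ and $Q_2$ have the Hodge property. So their orthogonal sum $\widetilde Q$ has at most two positive eigenvalues. By Lemma~\ref{recursion} and (\ref{push}),
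\begin{equation}\label{split}
Q(D)=Q_1(D)+Q_2(\overline D),
\end{equation}
so $Q$ is the restriction of $\widetilde Q$ to the vectors $(D,\overline D)$. We must show that one positive eigenvalue is lost in this restriction.

Put $z=\lambda-x$, and consider the linear form
$$\ell(D)=\int_X\Omega\,y^m\,\Phi_{\N/e}(\Pi_{S'}\overline D).$$
Formula (\ref{push}) gives $\pi_*(z\lambda^m)=y^m$ and $\pi_*(z^2\lambda^m)=-\tau y^m$. Together with (\ref{contract}) this yields
$$Q_1(\zeta_e,D)=\ell(D)=Q_2(z,\overline D),\qquad Q_1(\zeta_e)=\ell(\tau)=-Q_2(z).$$
Hence the vector $v=(\zeta_e,-z)$ satisfies $\widetilde Q(v)=0$, and it is orthogonal to every $(D,\overline D)$.

Assume first that $\ell\neq0$, and suppose that $Q$ is positive definite on a plane. Let $U$ be the image of this plane under $D\mapsto(D,\overline D)$. The domain of $\widetilde Q$ is then $U\oplus U^\perp$, and $\widetilde Q$ is negative semidefinite on $U^\perp$. The vector $v$ lies in $U^\perp$ and is isotropic, so by semidefiniteness it is orthogonal to $U^\perp$. Thus $v$ is orthogonal to everything. But its product with $(D,0)$ is $\ell(D)$, a contradiction.

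It remains to remove the assumption $\ell\neq0$. Fix an ample class $\kappa$, and for $\epsilon>0$ add $\epsilon\kappa$ to each of $x,y,\omega_1,\dots,\omega_p$. The hypotheses of the theorem are preserved, and we get forms $Q_\epsilon$ and $\ell_\epsilon$.

If $\nu=0$, take $D=\kappa$ and $\N'=\N/e$. If $\nu=1$, choose $f$ outside the closure of $S$, and take $D=\zeta_f$ and $\N'=\N/\{e,f\}$. In both cases $S'$ spans $\N'$ and contains none of its loops. So by Lemma~\ref{blocks}, $\Phi_{\N'}(\Pi_{S'})$ is given by a homogeneous polynomial $F(x,y)$ with $F(1,1)>0$. Using (\ref{contract}) when $\nu=1$, we find
$$\ell_\epsilon(D)=\int_X\kappa^{1-\nu}\,(y+\epsilon\kappa)^m\,F(x+\epsilon\kappa,y+\epsilon\kappa)\prod_{j=1}^p(\omega_j+\epsilon\kappa).$$
This is a polynomial in $\epsilon$ with leading coefficient $F(1,1)\int_X\kappa^{\dim X}>0$. Hence for all small $\epsilon>0$ we have $\ell_\epsilon\neq0$, and $Q_\epsilon$ has the Hodge property. So does the limit $Q$.
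\end{proof}

\begin{remark}
1. The proof was guided by the following picture, which it does not use. When $\N$ is represented by a subspace of $\C^E$, the map $\Phi_\N$ is equivariant integration over the closure of that subspace in $(\PP^1)^E$, the variety studied in \cite{ardila-boocher,huh-wang}. Then $Q$ behaves like the intersection form of a surface. Equation (\ref{split}) degenerates this surface into two components, and adding a multiple of $v$ twists a divisor by one of them.

2. Adjusting a class in this way is a familiar step in Hodge index arguments on degenerations; see Cartwright \cite{cartwright}. Guo and Mousa \cite{guo-mousa} recently used a one-parameter shift in a deletion-contraction proof of a quadratic inequality for matroid flats. Hodge index theorems for Schur classes of nef bundles are due to Ross and Toma \cite{ross-toma}. Their results cover Corollary~\ref{hclass} when $\M$ is a direct sum of circuits.
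\end{remark}

\section{Proof of log-concavity for the $g$-vector}
\label{g}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\M$ be a coloop-free matroid of rank $k$, and let $1\leq i\leq(k+1)/2$. Then
\begin{equation}\label{lc}
g_i^2\geq g_{i-1}g_{i+1}.
\end{equation}
If $g_i>0$ or $g_1\geq2$, then moreover
\begin{equation}\label{sharp}
(g_1-1)\,(g_i^2-g_{i-1}g_{i+1})\geq(g_{i+1}-g_i)(g_i-g_{i-1}).
\end{equation}
\end{theorem}

\begin{corollary}
The $g$-vector of a coloop-free matroid is a log-concave and unimodal $O$-sequence. If $g_i>0$, equality holds in (\ref{lc}) only when $g_{i-1}=g_i=g_{i+1}$.
\end{corollary}

\begin{proof}[Proof of Corollary]
The $g$-vector is an $O$-sequence by \cite{swartz,hausel}. So it has no internal zeros, and (\ref{lc}) makes it unimodal. If $g_i^2=g_{i-1}g_{i+1}>0$, let $\theta$ be the common ratio. Then (\ref{sharp}) reads $0\geq(\theta-1)^2g_{i-1}g_i$, so $\theta=1$.
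\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $2(i+1)\leq k+3$, Lemma~\ref{schubert} provides the variety $X=X_{k+2,\,i+1}$. Apply Theorem~\ref{index} to it with $\N=\M^*$, $S=E$ and $\Omega=1$. By (\ref{hphi}),
$$Q(x)=g_{i+1},\qquad Q(x,y)=g_i,\qquad Q(y)=g_{i-1}.$$
Both $g_{i-1}$ and $g_i$ are non-negative by (\ref{less}). So (\ref{lc}) follows from (\ref{reverse}).

For (\ref{sharp}) we bring in the third vector $\sigma=\sum_e\zeta_e$. By (\ref{square}), inside $\Phi=\Phi_{\M^*}$ we may replace $\zeta_e(y+\zeta_e)$ by $x\zeta_e$, and $\sigma^2$ by $\tau\sigma+\sum_{e\neq f}\zeta_e\zeta_f$, the sum being over ordered pairs. This gives
\begin{align*}
\Phi(\sigma\Pi_E)&=x\sum_{I\in\M}(n-|I|)\,y^{|I|}\tau^{k-|I|},\\
\Phi(\sigma^2\Pi_E)&=\tau\,\Phi(\sigma\Pi_E)+x^2\sum_{I\in\M}(n-|I|)(n-|I|-1)\,y^{|I|}\tau^{k-|I|}.
\end{align*}
To evaluate these, put
$$G(q)=\sum_jg_jq^j=\sum_{I\in\M}q^{|I|}(1-q)^{k+1-|I|},$$
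and let $T$ be the operator $TF=(n-(k+1)q)F-q(1-q)F'$. It multiplies $q^s(1-q)^{k+1-s}$ by $n-s$, and it acts on coefficients by
$$(TF)_j=(n-j)F_j-(k+2-j)F_{j-1}.$$
Write $u_j=(TG)_j$, $\alpha=n-i-1$ and $\beta=k+2-i$. Lemma~\ref{schubert} gives
\begin{align*}
Q(\sigma,x)&=u_{i+1}=\alpha g_{i+1}-(\beta-1)g_i,\\
Q(\sigma,y)&=u_i=(\alpha+1)g_i-\beta g_{i-1},\\
Q(\sigma)&=(u_{i+1}-u_i)+(T^2G-TG)_{i+1}=\alpha u_{i+1}-\beta u_i.
\end{align*}
So $\eta=\sigma-\alpha x+\beta y$ satisfies $Q(\eta,x)=Q(\eta,y)=g_i$ and $Q(\eta,\sigma)=0$. Since $g_1=n-k-1$, it follows that $Q(\eta)=(\beta-\alpha)g_i=(2-g_1)g_i$. The Gram matrix of $x,y,\eta$ is therefore
$$\begin{pmatrix}g_{i+1}&g_i&g_i\\ g_i&g_{i-1}&g_i\\ g_i&g_i&(2-g_1)g_i\end{pmatrix},$$
and its determinant is
$$g_i\Big((g_1-1)(g_i^2-g_{i-1}g_{i+1})-(g_{i+1}-g_i)(g_i-g_{i-1})\Big).$$

If $g_i>0$, then $Q(y+\epsilon x)>0$ for small $\epsilon>0$. So the matrix has exactly one positive eigenvalue, its determinant is non-negative, and (\ref{sharp}) follows. If $g_i=0$, then (\ref{sharp}) says $(g_1-2)g_{i-1}g_{i+1}\leq0$, which for $g_1\geq2$ follows from (\ref{lc}).
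\end{proof}

\begin{remark}
1. For a uniform matroid of rank $k\geq2$ with $g_1=c\geq2$ we have $g_j=\binom{c+j-1}{j}$ for $0\leq j\leq k$. Both sides of (\ref{sharp}) then equal $(c-1)^2g_i^2/((i+1)(c+i-1))$. So for no such $k$, $i$ and $g_1$ can the factor $g_1-1$ be lowered.

2. The direct sum of $\M$ with a circuit of size $m$ has $g$-numbers $h_j-h_{j-m}$. For large $m$, Theorem~\ref{main} applied to this sum gives the log-concavity of the whole $h$-vector of $\M$ \cite{adh}. In the same way (\ref{sharp}) specializes to the refinement of Berget, Spink and Tseng \cite[Theorem 10.1]{bst}.

3. The theorem covers the entire $g$-vector, and some bound on $i$ is necessary. The graph formed by three paths of lengths $4,4,2$ with common ends has $h=(1,2,3,4,5,6,5,4,2)$, so that $g_7^2<g_6g_8$. In this example the differences involved are negative. We have not been able to decide whether (\ref{lc}) persists beyond the middle for as long as the $h$-vector increases.
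\end{remark}

\section{Proof of log-concavity for the Lefschetz cokernels}
\label{cokernels}

Put $\Delta(i,j)=h_j-h_i$ and
$$\T=\{(i,j)\in\Z^2:\ -1\leq i\leq j\leq k-i\}.$$
By (\ref{less}), $\Delta$ is non-negative on $\T$. For a toric hyperk\"ahler variety $Y$ with matroid $\M$, it is the dimension of the cokernel of $L^{j-i}:H^{2i}(Y)\to H^{2j}(Y)$.

\begin{theorem}\label{triangle}
Let $\M$ be a coloop-free matroid of rank $k$, and let $v$ be one of $(1,1)$, $(1,0)$, $(0,1)$ and $(1,-1)$. If $u-v$, $u$ and $u+v$ lie in $\T$, then
$$\Delta(u)^2\geq\Delta(u-v)\,\Delta(u+v).$$
\end{theorem}

The line $i=-1$ carries the $h$-vector, and the line $j=i+1$ carries the $g$-vector. The line $i+j=k$ carries the complementary vector. This vector is a sum of $O$-sequences \cite[Proposition 4.4]{swartz2}, so it has no internal zeros, and we obtain:

\begin{corollary}
The complementary vector $(h_k-h_0,\,h_{k-1}-h_1,\,\dots)$ of a coloop-free matroid is log-concave and unimodal.
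\end{corollary}

\begin{proof}[Proof of Theorem~\ref{triangle}]
Let $u=(i,j)$. If $i=j$ then $v=(1,1)$ and both sides vanish, so assume $i<j$.

Let $w,t\geq0$ be integers with
\begin{equation}\label{range}
2t\leq k+w+2,
\end{equation}
and let $X'=\PP(\V)$ over $X_{k+w+1,\,t}$. By (\ref{push}) and Lemma~\ref{schubert}, a homogeneous polynomial $F$ of degree $\dim X'=k+w+2$ satisfies
\begin{equation}\label{integral}
\int_{X'}F(x,y,\lambda)=[q^t]\big(F(1,q,1)-F(1,q,q)\big).
\end{equation}
There are two admissible pairs on $X'$. One is $(x,y)$. The other is $(x+y-\lambda,\lambda)$, which comes from the quotient $\V\to\mathcal O(1)$. By Corollary~\ref{hclass} with $\Omega=\lambda^w$, the forms
$$Q(D)=\int_{X'}\lambda^wH(x,y)D^2,\qquad Q'(D)=\int_{X'}\lambda^wH(x+y-\lambda,\lambda)D^2$$
both have the Hodge property. From (\ref{integral}) we get, for $a+b+s=2$ and for $a+b=2$ respectively,
\begin{align*}
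\int_{X'}\lambda^wH(x,y)\,x^ay^b\lambda^s&=\Delta(t-b-w-s,\ t-b),\\
\int_{X'}\lambda^wH(x+y-\lambda,\lambda)\,x^ay^b&=\Delta(t-b-w,\ k-t+b).
\end{align*}
Now choose the form, the parameters and two classes $D,D'$ from the table.
$$\begin{array}{c|c|c|c|c|c}
v&\mbox{form}&w&t&D,D'&\mbox{condition (\ref{range})}\\ \hline
(1,1)&Q&j-i&j+1&x,y&i+j\leq k\\
(1,0)&Q&j-i-1&j&x,\lambda&i+j\leq k+1\\
(0,1)&Q&j-i-1&j+1&\lambda,y&i+j+1\leq k\\
(1,-1)&Q'&k-i-j&k-j+1&x,y&i\leq j
\end{array}$$
In each row $w,t\geq0$ and (\ref{range}) holds, because $i<j$ and $u,u+v\in\T$. The Gram matrix of $D,D'$ is in each case
$$\begin{pmatrix}\Delta(u+v)&\Delta(u)\\ \Delta(u)&\Delta(u-v)\end{pmatrix}.$$
As $\Delta(u-v)\geq0$, the theorem follows from (\ref{reverse}).
\end{proof}

\section{Comparison with pure $O$-sequences}
\label{pure}

A {\em pure $O$-sequence} counts by degree the divisors of a finite set of monomials of one degree. Stanley \cite{stanley} conjectured that every matroid $h$-vector is such a sequence. Hausel \cite{hausel} proved the $g$-inequalities for pure $O$-sequences, so for matroids they would follow from that conjecture. The same is not true of Theorem~\ref{main}, even if the log-concavity of $h$ is added as a hypothesis.

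Indeed, let $\Gamma$ be the set of monomials
$$1,\qquad z_1,\dots,z_5,\qquad z_1^2,\ z_2^2,\ z_3^2,\qquad z_1^3,\ z_2^3 .$$
The divisors of the monomials $z_0^{6-\deg\mu}\mu$ with $\mu\in\Gamma$ are exactly the monomials $z_0^a\mu$ with $\mu\in\Gamma$ and $a+\deg\mu\leq6$. So
$$(1,6,9,11,11,11,11)$$
is a pure $O$-sequence, and it is log-concave. Its $g$-vector $(1,5,3,2)$ has $g_2^2<g_1g_3$. Thus (\ref{lc}) is a restriction on matroids which neither Stanley's conjecture nor Dawson's detects. Our results do not decide Stanley's conjecture itself.

\end{document}
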